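# Landau damping and uniform-in-time convergence of splitting methods of any order for the Vlasov–Poisson equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faou, Horsin and Rousset proved that the Lie and Strang splittings of the one-dimensional Vlasov–HMF model are Landau damped and converge uniformly in time. We prove this for the Vlasov–Poisson equation on $\mathbb T^d\times\mathbb R^d$, in every dimension and for splitting methods of every order. The data lie in the critical Gevrey-3 class, and there is no CFL condition. A single plasma echo can be much stronger for the scheme than for the equation. We show that such echoes are rare by counting integer points near a curve. For the HMF model we also obtain every order in Sobolev regularity.

## 1. Introduction

### 1.1 Setting

Let $\hat u(k,\xi)=(2\pi)^{-d}\iint e^{-ik\cdot x-i\xi\cdot v}u\,dx\,dv$. On $\mathbb T^d\times\mathbb R^d$ consider
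$$\partial_tf+v\cdot\nabla_xf+E[f]\cdot\nabla_vf=0,\qquad E[f]=-\sum_{k\ne0}ikW_k\hat f(k,0)e^{ik\cdot x},\tag{1.1}$$
where $W_k=W_{-k}$ is real and $|W_k|\le C|k|^{-2}$. The Vlasov–Poisson equation is the case $W_k=\pm|k|^{-2}$. The HMF model is the case $d=1$ with $W_k=0$ for $|k|\neq1$.

Let $\mu(v)$ be a real equilibrium. Put $\hat\mu(\xi)=\int e^{-i\xi\cdot v}\mu\,dv$ and $K_k(t)=W_k|k|^2t\,\hat\mu(kt)$. We always assume the Penrose condition
$$1+\int_0^\infty e^{-zt}K_k(t)\,dt\ne0\qquad(\operatorname{Re}z\ge0,\ k\ne0).\tag{P}$$

Let $\mathcal T_tf=f(x-tv,v)$ and $\mathcal P_tf=f(x,v-tE[f](x))$. A splitting method with step $h$ is
$$f^{n+1}=\mathcal T_{a_{m+1}h}\mathcal P_{b_mh}\mathcal T_{a_mh}\cdots\mathcal P_{b_1h}\mathcal T_{a_1h}f^n,\qquad \sum a_i=\sum b_i=1.\tag{1.2}$$
The coefficients are real and may be negative. The method has *order* $p\ge1$ if, for noncommuting symbols $\mathsf X,\mathsf Y$,
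$$e^{ha_{m+1}\mathsf X}e^{hb_m\mathsf Y}\cdots e^{hb_1\mathsf Y}e^{ha_1\mathsf X}=e^{h(\mathsf X+\mathsf Y)}+O(h^{p+1}).$$

We start both evolutions from the same real datum $\mu+g^0$ and study the profiles
$$g(t,x,v)=f(t,x+tv,v)-\mu(v),\qquad g^n(x,v)=f^n(x+nhv,v)-\mu(v).$$
With $\langle Z\rangle=(1+|Z|^2)^{1/2}$, the Gevrey-3 and Sobolev norms are
$$\|u\|_{\lambda,N}^2=\sum_{|\alpha|\le N}\sum_k\int e^{2\lambda\langle k,\xi\rangle^{1/3}}|\partial_\xi^\alpha\hat u|^2d\xi,\qquad |u|_{r,\nu}=\|\langle v\rangle^\nu u\|_{H^r}.$$

### 1.2 Previous results

**The equation.** Nonlinear Landau damping is due to Mouhot and Villani [14]. Bedrossian, Masmoudi and Mouhot [3] proved it in Gevrey classes of index less than 3; see also [10]. Ionescu, Pausader, Wang and Widmayer [12] reached Gevrey-3. This class is critical because of plasma echoes [2]. Indeed, Luo [13] constructs small data, barely outside it, whose profile is unbounded in a Sobolev norm. For the HMF model, Sobolev regularity suffices (Faou and Rousset [8]).

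**The schemes.** For Vlasov–Poisson, convergence on bounded time intervals was proved for Strang splitting in [6] and for higher orders in [5]. The best global result I know is that of Faou, Horsin and Rousset [7], which treats only the HMF model and only the Lie and Strang methods. For data small in $|\cdot|_{S,\nu}$, they prove scattering of $g^n$ and the following errors, uniformly in time:

- $O(h)$ in $|\cdot|_{S-6,\nu-1}$ for Lie splitting, if $S\ge8$ and $\nu>3/2$;
- $O(h^2)$ in $|\cdot|_{S-7,\nu-2}$ for Strang splitting, if $S\ge9$ and $\nu>5/2$.

Bal [1] has related uniform-in-time results for the linear Schrödinger equation.

### 1.3 New results

Fix a method (1.2) of order $p\ge1$.

**Theorem 1 (Vlasov–Poisson).** *Let $d\ge1$, let $N>p+d/2$ be an integer, and let $0<\lambda<\lambda_0$. Assume (P) and $\|\mu\|_{\lambda_0,N}<\infty$. There are $\varepsilon_0,h_0,c,C>0$ such that the following holds whenever $\varepsilon:=\|g^0\|_{\lambda_0,N}\le\varepsilon_0$ and $0<h\le h_0$.*

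*(a) There is $g_h^\infty$ such that, for all $n\ge0$,*
$$\|g^n\|_{\lambda,N}\le C\varepsilon,\qquad\|g^n-g_h^\infty\|_{\lambda,N}\le C\varepsilon e^{-c(nh)^{1/3}}.$$

*(b) The exact solution is global, and*
$$\sup_{n\ge0}\|g^n-g(nh)\|_{\lambda,N-p}\le C\varepsilon h^p.$$

In particular, the numerical and exact scattering states differ by $O(\varepsilon h^p)$, and $\|f^n-f(nh)\|_{L^2\cap L^\infty}\le C\varepsilon h^p$ for all $n$. Since $\hat f^n(k,0)=\hat g^n(k,knh)$ for $k\ne0$, the theorem with a slightly larger $\lambda$ also gives
$$\|E[f^n]\|_\infty+h^{-p}\|E[f^n]-E[f(nh)]\|_\infty\le C\varepsilon e^{-\lambda(nh)^{1/3}}.$$

**Theorem 2 (HMF).** *For the HMF model, let $S\ge p+7$ be an integer and let $\nu>p+\frac12$. Assume (P) and $|\mu|_{S+4,\nu}<\infty$. If $\varepsilon:=|g^0|_{S,\nu}$ and $h$ are small enough, there is $g_h^\infty$ such that*
$$|g^n-g_h^\infty|_{r,\nu}\le C\varepsilon\langle nh\rangle^{r+3-S}\qquad(1\le r\le S-\tfrac72),$$
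$$\sup_{n\ge0}|g^n-g(nh)|_{S-p-\frac92,\,\nu-p}\le C\varepsilon h^p .$$

For $p=1,2$, Theorem 2 gives the error bounds of [7] with half a derivative more. For $p\ge3$ it is new. As in [7], only time is discretized.

### 1.4 The difficulty

The following heuristic is not used in the proofs. An echo passes from mode $k+1$ to mode $k$ near time $t=\zeta/k$, where $\zeta$ is the velocity frequency. It lasts for a time about $1/k$ and amplifies by $\varepsilon\zeta/k^3$. The product of these factors is $\exp(c(\varepsilon\zeta)^{1/3})$, which explains the class Gevrey-3.

If $hk\gg1$ and a kick falls inside the echo, the scheme applies it for a time about $h$. The factor becomes $\varepsilon h\zeta/k^2$. If this happened for every $k$, the product would be $\exp(c(\varepsilon h\zeta)^{1/2})$, which Gevrey-3 data cannot absorb. The HMF model has no such chains.

Lemma 3 shows that a periodic time grid meets few echoes of any one chain. We convert this into an arithmetic correction to the weight on the density. This is the main new idea. We also use the frozen-time formulation of [7], the coupling of density and energy estimates from [3], and a variant of the weight of [12].

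Implicit constants never depend on $h$, $\varepsilon$ or time.

## 2. The scheme as a transport equation

Put $c_i=a_1+\dots+a_i$ and assume $h(1+\max|c_i|)\le1$. Number the kicks by $j=nm+i-1$, where $n\ge0$ and $1\le i\le m$. Set
$$\theta_j=jh/m,\qquad I_j=[\theta_j,\theta_{j+1}),\qquad s_j=(n+c_i)h .$$
On $I_j$ let $s(\theta)=s_j$ and $\beta(\theta)=mb_i$. Then $|s(\theta)-\theta|\le\min(1,Ch)$. The function $\beta$ is bounded and $h$-periodic, with mean 1.

For $\sigma=(\sigma_l)_{l\ne0}$ with $\sigma_{-l}=\bar\sigma_l$, let $E_\sigma=-\sum_l ilW_l\sigma_le^{il\cdot x}$ and
$$Q_s[\sigma]u=-E_\sigma(x+sv)\cdot(\nabla_v-s\nabla_x)u .$$
This is a real divergence-free vector field, and
$$\widehat{Q_s[\sigma]u}(k,\xi)=-\sum_{l\ne0}W_l\sigma_l\;l\cdot(\xi-ks)\,\hat u(k-l,\xi-ls).\tag{2.1}$$
The function $F(\tau)=\mathcal T_{-s}\mathcal P_\tau\mathcal T_sF_0$ solves $\partial_\tau F=Q_s[\sigma]F$ with $\sigma_l=\hat F_0(l,ls)$. Hence $g^n=g_h(nh)$, where $g_h(0)=g^0$ and
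$$\partial_\theta g_h=\beta Q_{s_j}[\rho^j](\mu+g_h)\ \text{ on }I_j,\qquad\rho^j_k=\hat g_h(\theta_j,k,ks_j).\tag{2.2}$$
The scheme is defined for all $n$ and preserves weighted Sobolev regularity, since each substep is composition with a smooth shear.

Both stability and convergence will follow from estimates for one linear problem. Given $\sigma=(\sigma^j)$ and a real function $U(\theta)$, consider
$$\partial_\theta u=\beta Q_{s_j}[\rho^j](\mu+U)+\beta Q_{s_j}[\sigma^j]u\ \text{ on }I_j,\qquad\rho_k^j=\hat u(\theta_j,k,ks_j).\tag{2.3}$$
Here $u$ is real and right-continuous, $u(0)=e_0$, and $u$ jumps by $e_n$ at $\theta=nh$. We use (2.3) in two ways.

**(A)** A numerical solution started at any time $n_0h$, and set to zero before that time, solves (2.3) with $U=0$, $\sigma=\rho$ and a single jump.

**(B)** On each interval $[nh,(n+1)h)$, let $\bar g$ solve (2.2) with $\bar g(nh)=g(nh)$. Then $u=g_h-\bar g$ solves (2.3), with $U=\bar g$ and with $\sigma$ the density of $g_h$. We have $u(nh)=g^n-g(nh)$. The jumps are $e_0=0$ and the local errors
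$$e_{n+1}=\bar g((n+1)h^-)-g((n+1)h).$$

Integrating (2.3) and evaluating at $(k,ks_j)$ gives
$$\rho_k^j+\sum_{i<j}\Big(\int_{I_i}\beta\Big)K_k(s_j-s_i)\rho_k^i=\sum_{nh\le\theta_j}\hat e_n(k,ks_j)-\mathcal B(\rho,U)_k^j-\mathcal B(\sigma,u)_k^j,\tag{2.4}$$
where
$$\mathcal B(\sigma,u)^j_k=\sum_{i<j}\int_{I_i}\beta\sum_{l\ne0}W_l\,(k\cdot l)(s_j-s_i)\,\sigma_l^i\,\hat u(\theta,k-l,ks_j-ls_i)\,d\theta .$$

We record two elementary facts. The $s_i$ form $m$ arithmetic progressions of step $h$, so
$$h\sum_i\langle\xi-ls_i\rangle^{-2}\lesssim h+|l|^{-1}\qquad(l\neq0).\tag{2.5}$$
If $N'>d/2$ and a weight $B(k,\xi)$ varies by a bounded factor on unit balls, local Sobolev embedding gives
$$\sum_k\sup_\xi|B\hat u|^2\lesssim\sum_{|\alpha|\le N'}\|B\,\partial^\alpha_\xi\hat u\|_{\ell^2L^2}^2 .\tag{2.6}$$

## 3. Chains of discrete echoes

Put $t_j=s_j+2$. Then $1+\theta\le t_j\le3+\theta$ on $I_j$. Moreover,
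$$t_j-t_i\in h(\mathbb Z+\mathcal C),\tag{3.1}$$
where $\mathcal C$ is the set of the at most $m^2$ differences of $c_1,\dots,c_m$. Define
$$\omega(t,r)=\min(r^{1/5}t^{-4/5},\,r^{7/15}t^{-6/5}),\qquad\psi(\kappa)=\min(\kappa^{2/5},\kappa^{4/15}).$$
The function $\omega$ increases in $r$ and decreases in $t$, and $\omega(t,kt)=(k/t)\,\psi(t/k^2)$.

In this section $k,l$ are positive integers. A *node* is a pair $(j,k)$, and $k$ is its *mode*. An *edge* goes from $(i,l)$ to $(j,k)$, where $i<j$. To an edge we attach
$$\Delta=|t_j-t_i|,\qquad \mathfrak a=1+(h+k^{-1})\Delta,$$
$$D=|k-l|+|kt_j-lt_i|,\qquad\Omega=\int_{\theta_i}^{\theta_j}\omega(1+\theta,kt_j)\,d\theta .$$
In Section 5, $\mathfrak a$ will be the amplification of an echo, $D$ the frequency of the wave that mediates it, and $\Omega$ the decrease of the logarithm of the Gevrey weight. A *chain* is a finite sequence of edges, each starting where the previous one ends. Fix $\gamma=0.33<1/3$.

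**Lemma 3.** *For every $\eta\in(0,1]$ there is $C_\eta$, depending only on $\eta$ and $m$, such that every chain ending at $(j,k)$ satisfies*
$$\sum_{\rm edges}\big[\log\mathfrak a-\eta(D^{1/3}+\Omega)-C_\eta\big]\le C_\eta t_j^\gamma.\tag{3.2}$$

**Proof.** Let $C_1$ be large in terms of $\eta$ and $m$, and put
$$\chi=\log\mathfrak a-\tfrac\eta2(D^{1/3}+\Omega)-C_1 .$$
Call an edge *resonant* if $\chi>0$.

*Step 1: one resonant edge.* Write $t=t_j$, $\kappa_e=t/k^2$ and $G_e=ht/k$. Since $\mathfrak a\le1+2\Delta$ and $C_1$ is large, we have $\Delta\ge10(1+D)^2$. Consider the identity
$$l(t_j-t_i)=(l-k)t_j+(kt_j-lt_i).\tag{3.3}$$
It shows that $k\ne l$, since otherwise $\Delta\le D$. It also gives $l\Delta\le Dt$. Hence $t\ge10D$, and then $l\Delta\ge t-D\ge t/2$. Both $k/l$ and $l/k$ are at most $1+D$, so
$$\frac{t}{2k(1+D)}\le\Delta\le(1+D)^2\frac tk .$$
As $\theta_j-\theta_i\ge\Delta-2\ge\Delta/2$, we get
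$$\Omega\ge\frac\Delta2\,\omega(t,kt)\ge\frac{\psi(\kappa_e)}{4(1+D)},\qquad\text{so}\qquad\kappa_e\lesssim(2+D+\Omega)^8 .$$
Also $\mathfrak a\le1+(1+D)^2(G_e+\kappa_e)$. For large $C_1$ these bounds give
$$0<\chi\le\log_+G_e-\tfrac\eta4(D^{1/3}+\Omega)-C_1/2 .$$
Using also $G_e=hk\kappa_e\le k\kappa_e$, we conclude that
$$e^{C_1/2}\le G_e\le k^2,\qquad D,\kappa_e\le(\log G_e)^{25},\qquad\chi\le\log G_e\le2\log k.\tag{3.4}$$

*Step 2: short chains.* Take a chain starting at $(j_0,P)$ with $\sum D\le P/2$, and put $T=t_{j_0}$. We claim that
$$\sum\chi_+\le\tfrac\eta2\sum\Omega+C\min(P,T)^\gamma.\tag{3.5}$$
The implicit constants in this step do not depend on $C_1$.

Every node $(j,k)$ of the chain has $|k-P|\le P/2$ and $|kt_j-PT|\le P/2$. Thus
$$|t_j-PT/k|\le1,\qquad T/3\le t_j\le3T.\tag{3.6}$$
We may assume that there is a resonant edge. Put
$$G=hT/P,\qquad\kappa=T/P^2,\qquad M=(\log G)^{26}.$$
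On the chain, $G_e\asymp G$ and $\kappa_e\asymp\kappa$. By (3.4), we can make $G$ as large as we wish by increasing $C_1$. We then have
$$G\lesssim P^2,\qquad G\le T/P,\qquad\kappa\le M\le P/4,$$
and $D,\chi\le M$ on resonant edges. In particular $P\le T$.

Distinct resonant edges end at distinct modes. Indeed, by (3.6), two nodes with the same mode have values of $\theta$ within 4 of each other, whereas a resonant edge has $\theta_j-\theta_i\ge8$. Let $Y$ be the length of the smallest interval containing these terminal modes.

If $Y\ge1$, then by (3.6) the chain covers a $\theta$-interval of length at least $\frac49YT/P-4\ge YT/(4P)$. Therefore, in all cases,
$$\sum\Omega\ge\frac{YT}{4P}\,\omega(3T,PT/2)\gtrsim Y\psi(\kappa)\ge Y\kappa^{2/5}/M.\tag{3.7}$$

Fix an integer $q$ with $0<|q|\le M$, and fix $c'\in\mathcal C$. Let $\mathcal N$ be the number of resonant edges with $l-k=q$ and $t_j-t_i\in h(\mathbb Z+c')$. By (3.3) and (3.6), such an edge satisfies
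$$t_j-t_i=\frac{qPT}{k(k+q)}+O(M/P).$$
Since $hP=G/\kappa$, this implies
$$\operatorname{dist}(\phi(k),\mathbb Z)\le\vartheta:=\frac{CM\kappa}{G},\qquad\text{where }\ \phi(y)=\frac{qPT}{h\,y(y+q)}-c'.$$
On $[P/2,3P/2]$ we have
$$|\phi'|\asymp P\Lambda,\qquad|\phi''|\asymp\Lambda,\qquad\Lambda:=|q|\kappa^2/G .$$
We show that
$$\mathcal N\lesssim MY\kappa^{2/5}G^{-1/200}+P^{5/16+1/100}.\tag{3.8}$$

Suppose first that $\kappa\le P^{-5/8}$. We have $\vartheta\le1$ and $\vartheta/|\phi'|\lesssim MP/T\le1$. So each integer is within $\vartheta$ of $\phi(k)$ for only $O(1)$ values of $k$. Only $O(1+YP\Lambda)$ integers can occur. Thus
$$\mathcal N\lesssim1+MYP\kappa^2/G\le1+MY\kappa^{2/5}/G,$$
which gives (3.8).

Suppose next that $\kappa>P^{-5/8}$. Let $H=\lfloor G^{99/100}/\kappa\rfloor$, so that $1\le H\le1/(2\vartheta)$. The Fejér kernel $\sum_{|n|<H}(1-|n|/H)e^{2\pi iny}$ is nonnegative. It is at least $4H/\pi^2$ when $\operatorname{dist}(y,\mathbb Z)\le1/(2H)$.

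Van der Corput's second derivative test [9, Theorem 2.2] states that if $|\varphi''|\asymp\Lambda'$ on an interval of length $Y$, then the sum of $e^{2\pi i\varphi(k)}$ over its integers is $O((Y+1)\Lambda'^{1/2}+\Lambda'^{-1/2})$. Sum the Fejér kernel at the points $\phi(k)$, and apply the test to $\varphi=n\phi$. This gives
$$\begin{aligned}\mathcal N&\lesssim(Y+1)\big(H^{-1}+(H\Lambda)^{1/2}\big)+(H\Lambda)^{-1/2}\\&\lesssim(Y+1)\big(\kappa G^{-99/100}+(M\kappa)^{1/2}G^{-1/200}\big)+\kappa^{-1/2}G^{1/200}.\end{aligned}$$
Since $P^{-5/8}<\kappa\le M$ and $G\lesssim P^2$, (3.8) follows again.

Now sum (3.8) over $q$ and $c'$, and use $\chi\le M$ and (3.7):
$$\sum\chi_+\lesssim M^4G^{-1/200}\sum\Omega+M^3P^{0.3225}.$$
For large $C_1$, the factor $M^4G^{-1/200}$ is as small as we wish. Also $M\lesssim(\log 2P)^{26}$. This proves (3.5) and fixes $C_1$.

*Step 3: general chains.* Cut the chain into consecutive blocks as follows. A block starting at mode $P$ ends with the first edge at which its total $D_*=\sum D$ exceeds $P/2$. A short chain may be left over at the end.

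A block without its last edge is short. The last edge ends at a mode $k\le P+D_*<3D_*$. By (3.4), (3.5) and $\sum D^{1/3}\ge D_*^{1/3}$,
$$\sum_{\rm block}\big[\chi-\tfrac\eta2(D^{1/3}+\Omega)\big]\le C(2D_*)^\gamma+2\log(3D_*)-\tfrac\eta2D_*^{1/3}\le C_2,$$
because $\gamma<1/3$. If $C_\eta\ge C_1+C_2$, each block therefore contributes at most 0 to (3.2). The final short chain contributes $O(t_j^\gamma)$, by (3.5) and (3.6). ∎

Define $\Phi(j,k)$ as the supremum of the left side of (3.2) over all chains ending at $(j,k)$, including the empty chain. Then
$$0\le\Phi(j,k)\le C_\eta t_j^\gamma.\tag{3.9}$$
Appending an edge $(i,l)\to(j,k)$ to a chain shows that
$$\mathfrak a\,e^{-\Phi(j,k)}\le e^{C_\eta}e^{\eta(D^{1/3}+\Omega)}e^{-\Phi(i,l)}.\tag{3.10}$$

## 4. The discrete Volterra equation

From now on $k,l\in\mathbb Z^d$ again.

**Lemma 4.** *In the setting of Theorem 1, let $k\neq0$ and $\varpi(t)=e^{\lambda_*|kt|^{1/3}}$ with $0<\lambda_*<\lambda_0$. In the setting of Theorem 2, let $k=\pm1$ and $\varpi(t)=(1+|t|)^q$ with $0\le q\le S$. Suppose that*
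$$\rho_j+\sum_{i<j}\Big(\int_{I_i}\beta\Big)K_k(s_j-s_i)\rho_i=F_j\qquad(j\le J).$$
*Then, for $h\le h_0$,*
$$|\rho_J|\le C\max_{i\le J}\frac{|F_i|}{\varpi(s_J-s_i)},$$
*with $C$ and $h_0$ independent of $k$ and $J$.*

**Proof.** The weight $\varpi$ is submultiplicative. In the Gevrey case, $\varpi(t)|K_k(t)|\lesssim|k|^{-1}\langle kt\rangle^{-2}$. By (2.5), the sum defines an operator of norm $O(1/|k|)$ for the norm $\max_i|\rho_i|/\varpi(s_J-s_i)$. This settles all but finitely many $k$.

Fix one of the remaining $k$ and write $K=K_k$. In both settings, $K(0)=0$ and $\varpi(|K|+|K'|)\lesssim\langle t\rangle^{-2}$. View $\rho$ and $F$ as step functions of $\theta$, and put
$$\|y\|_*=\sup_{0\le\theta<\theta_{J+1}}\frac{|y(\theta)|}{\varpi(s_J-\theta)},\qquad R=\|\rho\|_* .$$
Convolution on $\mathbb R_+$ with a kernel in $L^1(\varpi)$ is bounded for this norm. All $O(\cdot)$ terms below are measured in it.

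Let $y=K*(\beta\rho)$. Then $\|y\|_*+\|y'\|_*\lesssim R$. Since $s(\theta)=\theta+O(h)$ and $K(0)=0$, the equation reads $\rho=F-y+O(hR)$. Substituting this in the definition of $y$ gives
$$y+K*y=K*(\beta F)-K*((\beta-1)y)+O(hR).$$
The primitive of $\beta-1$ vanishing at 0 is uniformly $O(h)$. One integration by parts therefore gives $K*((\beta-1)y)=O(hR)$.

We use Gelfand's weighted Paley–Wiener theorem [11, Chapter 4]. It states that if $\varpi\ge1$ is continuous and submultiplicative, $t^{-1}\log\varpi(t)\to0$, $K\in L^1(\mathbb R_+,\varpi)$, and (P) holds, then the resolvent kernel of $K$ belongs to $L^1(\mathbb R_+,\varpi)$. Hence $\|y\|_*\lesssim\|F\|_*+hR$. It follows that $R\lesssim\|F\|_*+hR$, and we take $h_0$ small. ∎

## 5. The linear estimate in Gevrey-3

In this section fix $\lambda>0$ and $0<\delta\le\lambda/20$ with $\lambda+5\delta<\lambda_0$. Fix an integer $N'$ with $d/2<N'\le N$, and write $\|\cdot\|_\lambda=\|\cdot\|_{\lambda,N'}$.

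### 5.1 Weights

For $r\ge1$ let $z=((1+\theta)r^{-2/3})^{1/5}$ and
$$A(\theta,r)=\exp\Big(r^{1/3}\Big[\lambda+\frac\delta{1+\theta}+\frac\delta{1+z}\Big]\Big),\qquad B(\theta,r)=rA(\theta,r).$$
Note that $\omega(1+\theta,r)=r^{1/3}(1+\theta)^{-1}\min(z,1/z)$. Differentiation gives
$$0\le\partial_r\log A\le\frac{\lambda+3\delta}{3r^{2/3}},\qquad-\partial_\theta\log A\ge\frac{\delta r^{1/3}}{(1+\theta)^2}+\frac\delta{20}\,\omega(1+\theta,r).\tag{5.1}$$

For frequencies $Z=Z_1+Z_2$ we write $r=\langle Z\rangle$, $r_1=\langle Z_1\rangle$ and $r_2=\langle Z_2\rangle$. At fixed $\theta$, (5.1) implies
$$\frac{A(r)}{A(r_1)}\le\begin{cases}e^{(\lambda+3\delta)r_2^{1/3}}&\text{always},\\ e^{(\lambda/3+\delta)r_2^{1/3}}&\text{if }r_2\le r_1.\end{cases}\tag{5.2}$$
The same holds with the indices 1 and 2 exchanged. Note that $\lambda/3+2\delta<\lambda/2$.

Let $|k|_1$ be the $\ell^1$ norm of $k$, a positive integer. The weight for the density is
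$$w_j(k)=A(\theta_j,\langle k,ks_j\rangle)\,e^{-\Phi(j,|k|_1)} .$$

To choose the parameter $\eta$ in $\Phi$, take $i<j$, $Z=(k,ks_j)$ and $Z_1=(l,ls_i)$. The edge $(i,|l|_1)\to(j,|k|_1)$ has
$$D\le3|k-l|_1+|ks_j-ls_i|_1\lesssim r_2 .$$
Since $r\gtrsim|k|_1t_j$, (5.1) gives $A(\theta_j,r)\le A(\theta_i,r)e^{-c\delta\Omega}$. Fix $\eta$ small in terms of $\delta$ and $d$. Then (3.10) yields the key inequality
$$\big(1+(h+|k|^{-1})|s_j-s_i|\big)\,w_j(k)\lesssim w_i(l)\,e^{\delta r_2^{1/3}}\frac{A(\theta_i,r)}{A(\theta_i,r_1)}.\tag{5.3}$$

Let $\Gamma(\theta)=\exp(C_\eta(3+\theta)^\gamma)$. By (3.9), $e^{\Phi(j,\cdot)}\le\Gamma$ on $I_j$. Define
$$\|\sigma\|_{X_J}^2=\sum_{k\ne0}\max_{j\le J}|w_j(k)\sigma_k^j|^2,\qquad\|u\|_B^2=\sum_{|\alpha|\le N'}\|B(\theta,\langle k,\xi\rangle)\,\partial_\xi^\alpha\hat u\|_{\ell^2L^2}^2,$$
$$\|u\|_{Y_J}=\sup_{\theta\le\theta_J}\Big(\|u(\theta)\|_{3\lambda/4}+\frac{\|u(\theta)\|_B}{(1+\theta)^3\Gamma(\theta)}\Big),$$
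with $\|\sigma\|_{X_{-1}}=0$. Because $\gamma<1/3$, for every $\lambda'<\lambda$ there is $c>0$ such that
$$\sum_le^{\lambda'\langle l,ls_j\rangle^{1/3}}|\sigma_l^j|\lesssim e^{-c\theta^{1/3}}\|\sigma\|_{X_j}\qquad(\theta\in I_j).\tag{5.4}$$

### 5.2 The estimate

**Proposition 5.** *There is $\varepsilon_1>0$ with the following property for $h\le h_0$. Let $u$ solve (2.3), with $v^\alpha u$ piecewise continuous in $H^\infty$ for $|\alpha|\le N'$. Assume*
$$\|\sigma\|_{X_{J-1}}\le\varepsilon_1,\qquad\sup_\theta\|U\|_{\lambda+5\delta}\le\varepsilon_1,\qquad\mathcal E:=\sum_n\|e_n\|_{\lambda+5\delta}<\infty .$$
*Then $\|\rho\|_{X_J}+\|u\|_{Y_J}\lesssim\mathcal E$, uniformly in $J$. Moreover, for $\lambda'<\lambda$ and $\theta<\theta_J$, between the jumps,*
$$\|\partial_\theta u\|_{\lambda'}\lesssim\mathcal Ee^{-c\theta^{1/3}}.\tag{5.5}$$

**Proof.** Write $X=\|\rho\|_{X_J}$ and $Y=\|u\|_{Y_J}$. Step 4 shows that both are finite.

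*Step 1: the density.* We claim that, for arbitrary $\sigma$ and $u$,
$$\|\mathcal B(\sigma,u)\|_{X_J}\lesssim\|\sigma\|_{X_{J-1}}\|u\|_{Y_J}.\tag{5.6}$$
Use the frequencies of (5.3), so that $\hat u$ is evaluated at $Z_2$. The coefficient in $\mathcal B$ is $O(|k||s_j-s_i|/|l|)$. Put $\sigma_l^*=\max_{i<J}w_i(l)|\sigma^i_l|$.

Consider first the terms with $r_2\le r_1$. We have $|k|/|l|\lesssim r_2$, and so $(h+|k|^{-1})^{-1}\lesssim r_2(h+|l|^{-1})^{-1}$. By (2.6), $|\hat u(\theta,Z_2)|\lesssim e^{-\frac34\lambda r_2^{1/3}}\|u\|_{Y_J}$. By (5.2) and (5.3), these terms contribute to $w_j(k)|\mathcal B^j_k|$ at most
$$C\|u\|_{Y_J}\sum_l\frac{\sigma_l^*}{\langle k-l\rangle^{d+1}}\cdot\frac{h\sum_i\langle ks_j-ls_i\rangle^{-2}}{h+|l|^{-1}} .$$
The last fraction is bounded, by (2.5). Young's inequality gives the required $\ell^2_k$ bound.

For the terms with $r_1<r_2$, use
$$|k||s_j-s_i|\le|ks_j-ls_i|+|k-l||s_i|\lesssim\langle\theta\rangle r_2$$
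and
$$w_j(k)\le A(\theta,r)\le A(\theta,r_2)e^{\lambda r_1^{1/3}/2}\qquad(\theta\in I_i).$$
Their contribution is at most
$$C\sum_{i<J}\int_{I_i}\langle\theta\rangle\sum_le^{\lambda r_1^{1/3}/2}|\sigma_l^i|\,\sup_\xi|B\hat u|(\theta,k-l,\xi)\,d\theta .$$
By Young's inequality, (2.6) and (5.4), its $\ell^2_k$ norm is at most
$$C\|\sigma\|_{X_{J-1}}\|u\|_{Y_J}\int_0^\infty\langle\theta\rangle^4\Gamma(\theta)e^{-c\theta^{1/3}}d\theta .$$
The integral is finite, so (5.6) holds.

Taking $l=k$ in (5.3) gives $w_j(k)\lesssim w_i(k)e^{(\lambda+4\delta)|k(s_j-s_i)|^{1/3}}$. Thus Lemma 4, with $\lambda_*=\lambda+4\delta$, bounds $X$ by a constant times the $X_J$ norm of the right side of (2.4). The jumps contribute $O(\mathcal E)$ by (2.6). Also $\|U\|_{Y_J}\lesssim\varepsilon_1$. Hence
$$X\lesssim\mathcal E+\varepsilon_1X+\varepsilon_1Y.\tag{5.7}$$

*Step 2: the top norm.* On $I_j$ take $Z=(k,\xi)$ and $Z_1=(l,ls_j)$. Then
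$$|W_l\,l\cdot(\xi-ks_j)|\lesssim\langle\theta\rangle r_2/|l|,\qquad B(r_1)\lesssim|l|\langle\theta\rangle\Gamma(\theta)w_j(l).\tag{5.8}$$
We also have
$$B(r)+r_2|B(r)-B(r_2)|\lesssim e^{\lambda r_1^{1/3}/2}(rr_2)^{1/6}B(r_2)+e^{\lambda r_2^{1/3}/2}B(r_1).\tag{5.9}$$
To check this, distinguish three cases.

- If $r_1\le r_2/2$, then $r\asymp r_2$. Use the mean value theorem, $\partial_rB\lesssim r^{-2/3}B$, and (5.2).
- If $r_2/2\le r_1\le r_2$, use (5.2) and absorb all polynomial factors in $e^{\lambda r_1^{1/3}/2}$.
- If $r_2\le r_1$, use (5.2) and absorb the powers of $r_2$ in $e^{\lambda r_2^{1/3}/2}$.

For the source term we use another consequence of (5.2):
$$r_2B(r)\lesssim e^{(\lambda+4\delta)r_2^{1/3}}B(r_1).\tag{5.10}$$

The function $u_\alpha=v^\alpha u$ satisfies
$$\partial_\theta u_\alpha=\beta Q[\sigma]u_\alpha+\beta\big(E_\sigma(x+s_jv)\cdot\nabla_vv^\alpha\big)u+\beta v^\alpha Q[\rho](\mu+U).$$
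Apply the Fourier multiplier $B$, pair with $Bu_\alpha$, and sum over $|\alpha|\le N'$. Since $Q[\sigma]$ is skew-adjoint, the first term contributes only through the commutator $[B,Q[\sigma]]$.

Estimate this commutator and the second term by (5.9), and the third term by (5.10). In Young's inequality, put the density in $\ell^2$ when it carries the factor $B(r_1)$. The other factor is then in $\ell^1_kL^2_\xi$, which costs an arbitrarily small amount of Gevrey radius. Otherwise put the density in $\ell^1$ and use (5.4). With (5.1) and (5.8) we obtain
$$\begin{aligned}\frac12\frac d{d\theta}\|u\|_B^2+\frac{\delta}{(1+\theta)^2}\|u\|^2_{r^{1/6}B}\le{}&C\varepsilon_1\langle\theta\rangle e^{-c\theta^{1/3}}\|u\|^2_{r^{1/6}B}\\&+C\langle\theta\rangle^2\Gamma(\theta)\big(\varepsilon_1\|u\|_{3\lambda/4}+\|\rho\|_{X_j}\big)\|u\|_B .\end{aligned}$$
For small $\varepsilon_1$, the first term on the right is absorbed. Integrating and adding the jumps gives
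$$\|u(\theta)\|_B\lesssim\mathcal E+(1+\theta)^3\Gamma(\theta)(X+\varepsilon_1Y).\tag{5.11}$$

*Step 3: lower norms.* For $\lambda'<\lambda$, formula (2.1) and $r^{1/3}\le r_1^{1/3}+r_2^{1/3}$ give
$$\|Q_s[\sigma]F\|_{\lambda'}\lesssim\langle s\rangle\Big(\sum_le^{\lambda'\langle l,ls\rangle^{1/3}}|\sigma_l|\Big)\|F\|_\lambda.\tag{5.12}$$
Combine this with (5.4) and $\|u\|_\lambda\le(1+\theta)^3\Gamma(\theta)Y$. We get
$$\|\partial_\theta u\|_{\lambda'}\lesssim e^{-c\theta^{1/3}}(X+\varepsilon_1Y).$$
Taking $\lambda'=3\lambda/4$ and using (5.11) yields $Y\lesssim\mathcal E+X+\varepsilon_1Y$. Together with (5.7), this proves all the assertions for small $\varepsilon_1$.

*Step 4: finiteness.* We argue by induction on $j$, starting from $\|u\|_{Y_0}\lesssim\mathcal E$. If $\|u\|_{Y_j}<\infty$, then $\|\rho\|_{X_j}<\infty$ by (2.6).

On $I_j$, repeat Step 2 with the bounded weight $B_R(r)=B(\bar r)$, where $\bar r=\min(r,R)$. The same three cases give, uniformly in $R$,
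$$B_R(r)+r_2|B_R(r)-B_R(r_2)|\lesssim\Big(e^{\lambda r_1^{1/3}/2}(\bar r\bar r_2)^{1/6}+r_2^{-d-1}B(r_1)\Big)B_R(r_2).$$
In the first case, the difference vanishes unless $r_2\le2R$. In the third case with $r_2>R$, the left side is at most $2r_2B(R)$, and $B(r_1)\gtrsim r_2^{d+2}$.

The term containing $(\bar r\bar r_2)^{1/6}$ is absorbed as before. Gronwall's lemma then bounds $\|u\|_{B_R}$ on $I_j$, uniformly in $R$, together with the time integral of $\|u\|^2_{\bar r^{1/6}B_R}$. Letting $R\to\infty$ gives $\|u\|_{Y_{j+1}}<\infty$ and justifies Step 2. ∎

## 6. The structure of the local error

Define the bilinear map $V_t(F,F')=Q_t[\sigma]F'$, where $\sigma_l=\hat F(l,lt)$. Fix $t_0=nh$. After rescaling time, both the exact step and the numerical step from $F_0=\mu+g(t_0)$ solve
$$F(y)=F_0+h\int_0^y\tilde\beta(y')\,V_{t_0+h\tilde c(y')}(F(y'),F(y'))\,dy',\qquad0\le y\le1.\tag{6.1}$$
For the exact step, $(\tilde\beta,\tilde c)=(1,y)$. For the numerical step, $(\tilde\beta,\tilde c)=(mb_i,c_i)$ on $[\frac{i-1}m,\frac im)$.

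Order $p$ implies that the iterated integrals
$$\int_{0<y_1<\dots<y_a<y}\ \prod_{i=1}^a\tilde\beta(y_i)\,\tilde c(y_i)^{\alpha_i}\,dy_i\tag{6.2}$$
agree at $y=1$ for the two choices whenever their *weight* $\sum(\alpha_i+1)$ is at most $p$. These are standard order conditions [4, §2.4]. To derive them, multiply the identity defining order $p$ by $e^{-h\mathsf X}$. Both sides become time-ordered exponentials of
$$\sum_\alpha h^{\alpha+1}\tilde\beta\,\tilde c^{\,\alpha}\,\mathsf Y_\alpha,\qquad\mathsf Y_\alpha=(-\operatorname{ad}_{\mathsf X})^\alpha\mathsf Y/\alpha! .$$
Words in the $\mathsf Y_\alpha$ have distinct leading monomials, so they are linearly independent. Their coefficients (6.2) must therefore agree.

Suppose that we have defined *classes* $0,1,\dots,p$ of functions, each contained in the next. Each class is given by bounds on certain seminorms, uniform in $h$ and $n$. An *average* means an integral against a signed measure of uniformly bounded total variation.

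**Lemma 6.** *Assume the following.*

1. *Both solutions $F(y)$ of (6.1) have class 0.*
2. *If $F,F'$ have class $q$, $q+\alpha<p$ and $|t-t_0|\le1$, then $\partial_t^\alpha V_t(F,F')$ has class $q+\alpha+1$.*

*Then $h^{-p-1}e_{n+1}$ is an average of terms $\partial_t^\alpha V_t(F,F')$, where $0\le\alpha\le p$, $|t-t_0|\le1$, and $F,F'$ have class $p-\alpha$.*

**Proof.** For $1\le q\le p$ define
$$F_q(y)=\sum_{\alpha+q'+q''=q-1}\int_0^y\tilde\beta\,\frac{\tilde c^{\,\alpha}}{\alpha!}\,(\partial_t^\alpha V)_{t_0}(F_{q'},F_{q''})\,dy'.$$
By induction, $F_q$ has class $q$. A product of two integrals (6.2) is a sum of such integrals, obtained by interleaving the variables, and the weights add. So $F_q(y)$ is a linear combination of integrals (6.2) of weight $q$, with coefficients independent of $(\tilde\beta,\tilde c)$. Hence $F_q(1)$ is the same for the two steps.

Put $R_q=h^{-q}(F-\sum_{i<q}h^iF_i)$, so that $R_0=F$. We claim that, for $1\le q\le p+1$, $R_q$ is an average of terms $\partial_t^\alpha V_t$ with $\alpha\le q-1$ and both arguments of class $q-1-\alpha$. In particular, $R_q$ has class $q$ if $q\le p$.

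To prove the claim by induction, apply Taylor's formula in (6.1):
$$hV_{t_0+h\tilde c}=\sum_{\alpha\le q-2}h^{\alpha+1}\frac{\tilde c^{\,\alpha}}{\alpha!}(\partial_t^\alpha V)_{t_0}+h^q\cdot\big(\text{an average of }\partial_t^{q-1}V_t\big).$$
In both arguments of the term with index $\alpha$, insert
$$F=\sum_{i<q-1-\alpha}h^iF_i+h^{q-1-\alpha}R_{q-1-\alpha}.$$
The terms carrying a power of $h$ less than $q$ add up to $\sum_{1\le i<q}h^iF_i$. All other terms have the claimed form.

Finally, $h^{-p-1}e_{n+1}$ is the difference of the two functions $R_{p+1}(1)$. ∎

## 7. Proof of Theorem 1

**Part (a).** Apply Proposition 5 in case (A), with $N'=N$ and with its parameter $\lambda$ replaced by some $\tilde\lambda\in(\lambda,\lambda_0)$. If $\|\rho\|_{X_{J-1}}\le\varepsilon_1$, the proposition gives $\|\rho\|_{X_J}\le C\varepsilon$, which is at most $\varepsilon_1$ for small $\varepsilon_0$. By induction this holds for all $J$. Then (5.5) gives
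$$\|\partial_\theta g_h\|_{\lambda,N}\lesssim\varepsilon e^{-c\theta^{1/3}},$$
and (a) follows by integration. The same argument applies to a numerical solution started at any time $n_0h$, with the same constants.

**The exact solution.** Apply these bounds to Lie splitting, for which $\beta\equiv1$. The functions $\hat g_h(\theta,k,\xi)$ are equicontinuous and bounded by $C\varepsilon e^{-\lambda\langle k,\xi\rangle^{1/3}}$. A subsequence converges locally uniformly as $h\to0$. By dominated convergence in the integrated Fourier form of (2.2), the limit is the profile of a global solution of (1.1). By lower semicontinuity it satisfies the bounds in (a). It is unique by the usual weighted $L^2$ estimate for the difference of two solutions.

**Part (b).** Choose $\lambda<\lambda_3<\lambda_2<\lambda_1<\lambda_0$. For small $\varepsilon_0$, the two preceding paragraphs give
$$\sup_\theta\big(\|g_h\|_{\lambda_1,N}+\|g\|_{\lambda_1,N}+\|\bar g\|_{\lambda_2,N}\big)\lesssim\varepsilon.\tag{7.1}$$

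Let $F_{\ne}$ denote $F$ minus its $x$-average. Say that $F$ has class $q$ if
$$\|F\|_{\lambda',N-q}\lesssim_{\lambda'}1,\qquad\|F_{\neq}\|_{\lambda',N-q}\lesssim_{\lambda'}\varepsilon\qquad\text{for every }\lambda'<\lambda_2 .$$
For $q+\alpha\le p$ and $\lambda'<\lambda''$ we have
$$\|\partial_t^\alpha V_t(F,F')\|_{\lambda',N-q-\alpha}\lesssim e^{-c|t|^{1/3}}\|F_{\ne}\|_{\lambda'',N-q}\|F'\|_{\lambda'',N-q}.\tag{7.2}$$
Indeed, in (2.1) each $t$-derivative either applies $\pm l\cdot\nabla_\xi$ to $\hat F$ or $\hat F'$, or replaces $l\cdot(\xi-kt)$ by $-l\cdot k$. Since $N-q-\alpha>d/2$, (2.6) bounds the derivatives of $\hat F$ of order at most $\alpha$ at $(l,lt)$ by
$$Ce^{-\lambda''\langle l,lt\rangle^{1/3}}\|F_{\ne}\|_{\lambda'',N-q}.$$
Now argue as for (5.12). The gap $\lambda''-\lambda'$ absorbs all polynomial factors and supplies the decay in $t$.

Estimates (7.1) and (7.2) verify the hypotheses of Lemma 6. That lemma and (7.2) give
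$$\|e_{n+1}\|_{\lambda_3,N-p}\lesssim\varepsilon h^{p+1}e^{-c(nh)^{1/3}},\qquad\text{hence}\qquad\sum_n\|e_n\|_{\lambda_3,N-p}\lesssim\varepsilon h^p .$$

Apply Proposition 5 in case (B), with $N'=N-p$ and parameters $\tilde\lambda>\lambda$ and $\delta$ such that $\tilde\lambda+5\delta\le\lambda_3$. Its smallness hypotheses follow from (7.1), from (2.6), and from $w_j(k)\le e^{(\tilde\lambda+2\delta)\langle k,ks_j\rangle^{1/3}}$. Integrating (5.5) and adding the jumps gives $\sup_\theta\|u\|_{\lambda,N-p}\lesssim\varepsilon h^p$. Since $u(nh)=g^n-g(nh)$, this is (b). ∎

## 8. Proof of Theorem 2

Only the density modes $\pm1$ matter, and they are complex conjugates. Write $|\sigma|=|\sigma_1|$. We omit the weight index $\nu'\in(\frac12,\nu]$ when it is fixed. We use three standard inequalities (compare [7, 8]). The first two are
$$|\partial_\xi^\alpha\hat u(k,\xi)|\lesssim\langle k,\xi\rangle^{-r}|u|_{r,\nu'}\qquad(\alpha<\nu'-\tfrac12),\tag{8.1}$$
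$$|Q_s[\sigma]u|_r\lesssim|\sigma|\big(\langle s\rangle^{r+1}|u|_1+\langle s\rangle|u|_{r+1}\big)\qquad(r\ge0).\tag{8.2}$$
The third states that if $\partial_\theta u=\beta Q_s[\sigma]u+F$ and $r\ge1$ is an integer, then
$$\frac d{d\theta}|u|_r\lesssim|\sigma|\big(\langle s\rangle^{r+1}|u|_1+\langle s\rangle^2|u|_r\big)+|F|_r.\tag{8.3}$$
Here (8.1) is Sobolev embedding, and (8.2) follows from (2.1). For (8.3), the transport term drops out by skew-adjointness. A commutator term with $i\ge1$ derivatives on the coefficient is $O(|\sigma|\langle s\rangle^{i+1}|u|_{r+1-i})$, and one interpolates between $i=1$ and $i=r$.

**Proposition 7.** *Let $L$ be an integer with $6\le L\le S$, and let $\varepsilon_1$ and $h$ be small. Let $u$ solve (2.3). Assume*
$$|\sigma^j|\le\varepsilon_1\langle\theta_j\rangle^{1-L}\quad(j<J),\qquad|U|_{L-7/2}+\langle\theta\rangle^{-3}|U|_{L+1}\le\varepsilon_1,$$
*and, for all $j$,*
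$$\sum_{nh\le\theta_j}\Big(|e_n|_{L-7/2}+\langle\theta_j\rangle^{-3}|e_n|_L+\langle\theta_j\rangle^{L-1}|\hat e_n(1,s_j)|\Big)\le\mathcal E.\tag{8.4}$$
*Put*
$$X=\max_{j\le J}\langle\theta_j\rangle^{L-1}|\rho^j|,\qquad Y=\sup_{\theta\le\theta_J}\big(|u|_{L-7/2}+\langle\theta\rangle^{-3}|u|_L\big).$$
*Then $X+Y\lesssim\mathcal E$. Moreover, between the jumps, $|\partial_\theta u|_r\lesssim\mathcal E\langle\theta\rangle^{r+2-L}$ for $1\le r\le L-\frac72$ and $\theta<\theta_J$.*

**Proof.** By (8.2) and (8.3), $\frac d{d\theta}|u|_L\lesssim(X+\varepsilon_1Y)\langle\theta\rangle^2$. Interpolation gives $|u|_{L-5/2}\lesssim Y\langle\theta\rangle$ and $|U|_{L-5/2}\lesssim\langle\theta\rangle$. So (8.2) gives
$$|\partial_\theta u|_r\lesssim(X+\varepsilon_1Y)\langle\theta\rangle^{r+2-L}\qquad(1\le r\le L-\tfrac72),$$
which is integrable in $\theta$. Thus $Y\lesssim\mathcal E+X+\varepsilon_1Y$.

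For $l=\pm1$ and $\theta\in I_i$ we have $\langle s_j-ls_i\rangle\gtrsim\langle\theta_j-\theta\rangle$. By (8.1),
$$|\mathcal B(\sigma,u)_1^j|\lesssim\varepsilon_1Y\int_0^{\theta_j}\langle\theta\rangle^{1-L}\min\Big(\langle\theta\rangle^3\langle\theta_j-\theta\rangle^{1-L},\ \langle\theta_j-\theta\rangle^{9/2-L}\Big)d\theta .$$
Use the first entry of the minimum for $\theta\le\theta_j/2$ and the second otherwise. Since $L\ge6$, the integral is $O(\langle\theta_j\rangle^{1-L})$. The term $\mathcal B(\rho,U)$ is treated in the same way. Lemma 4 with $\varpi(t)=(1+|t|)^{L-1}$ now gives $X\lesssim\mathcal E+\varepsilon_1(X+Y)$, and the result follows. ∎

**Damping.** Apply Proposition 7 in case (A) with $L=S$, by induction on $J$ as in Section 7. This gives the scattering estimate of Theorem 2, together with
$$\langle\theta\rangle^{S-1}|\rho|+|g_h|_{S-7/2,\nu}+\langle\theta\rangle^{-3}|g_h|_{S,\nu}\lesssim\varepsilon.\tag{8.5}$$
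The compactness argument of Section 7 gives the same bounds for $g$.

**One step from exact data.** Fix $t_0=nh$ and put $T=\langle t_0\rangle$. For $\theta_j\ge t_0$, (8.1) and (8.5) give
$$|\hat g(t_0,1,s_j)|\lesssim\varepsilon T^3\langle\theta_j\rangle^{-S}\lesssim\varepsilon\langle\theta_j\rangle^{3-S}.$$
So Proposition 7, with $L=S-2$, applies to the numerical solution started from $g(t_0)$ at time $t_0$. On $[t_0,t_0+h)$, the density of $\bar g$ is therefore $O(\varepsilon T^{3-S})$, and $|\bar g|_{1,\nu}\lesssim\varepsilon$. By (8.2) and (8.3), $|\bar g|_{r,\nu}\lesssim|g(t_0)|_{r,\nu}+\varepsilon T^{r+4-S}$ for integers $1\le r\le S$. Hence
$$|\bar g|_{S-4,\nu}+T^{-3}|\bar g|_{S-1,\nu}+T^{-4}|\bar g|_{S,\nu}\lesssim\varepsilon.\tag{8.6}$$

**The local error.** Now let $L=S-p-1$, so that $6\le L\le S-2$. Say that a real function $F$ has class $q$ if
$$|F|_{L-2,\nu-q}+T^{-4}|F|_{S-q,\nu-q}\lesssim1$$
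and
$$|\partial_\xi^\alpha\hat F(1,\xi)|\lesssim\varepsilon T^{3-S}\qquad(|\xi-t_0|\le1,\ \alpha\le p-q).$$

Both solutions of (6.1) have class 0. The norm bounds are (8.5) and (8.6). The pointwise bound holds at $y=0$ by (8.1). It persists for $0\le y\le1$ by integrating (2.1), because the density is $O(\varepsilon T^{3-S})$.

Let $F,F'$ have class $q$, with $q+\alpha\le p$ and $|t-t_0|\le1$. Put $G=\partial_t^\alpha V_t(F,F')$. Each $t$-derivative differentiates $\hat F(l,lt)$, produces a factor $\pm iv$, or replaces $\partial_v-t\partial_x$ by $-\partial_x$. As in (8.2),
$$|G|_{r,\nu-q-\alpha}\lesssim\varepsilon T^{3-S}\big(T^{r+1}+T|F'|_{r+1,\nu-q}\big).\tag{8.7}$$
For $\xi\ge t_0-1$ we have $\langle\xi+t\rangle\gtrsim\langle\xi-t\rangle$. For such $\xi$, and for $\alpha'\le p-q-\alpha$, (2.1) and (8.1) give
$$|\partial_\xi^{\alpha'}\hat G(1,\xi)|\lesssim\varepsilon T^{3-S}\langle\xi-t_0\rangle^{1-r}|F'|_{r,\nu-q}.\tag{8.8}$$

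If $q+\alpha<p$, use (8.7) with $r=L-2$ and with $r=S-q-\alpha-1$, and use (8.8) with $r=1$. Since $S\ge8$, this shows that $G$ has class $q+\alpha+1$. So Lemma 6 applies.

Every class satisfies $|F'|_{L-2}\lesssim1$ and $|F'|_{L+1}\lesssim T^4$, and hence $|F'|_L\lesssim T^{8/3}$. Lemma 6, (8.7) and (8.8) therefore give
$$|e_{n+1}|_{L-7/2,\nu-p}\lesssim\varepsilon h^{p+1}T^{-3/2},\qquad|e_{n+1}|_{L,\nu-p}\lesssim\varepsilon h^{p+1}T^2,$$
and, for $\xi\ge t_0-1$,
$$|\hat e_{n+1}(1,\xi)|\lesssim\varepsilon h^{p+1}T^{3-S}\min\big(\langle\xi-t_0\rangle^{-3},\ T^{8/3}\langle\xi-t_0\rangle^{1-L}\big).$$

**Conclusion.** Sum these bounds over $t_0=nh\le\theta_j$, with $\xi=s_j$. In the last one, use the first entry of the minimum for $t_0\ge\theta_j/2$ and the second otherwise. Since $3-S\le1-L$ and $3-S+\frac83<-1$, we obtain (8.4) with $\nu'=\nu-p$ and $\mathcal E\lesssim\varepsilon h^p$.

In case (B), the other hypotheses of Proposition 7 follow from (8.5) and (8.6). Hence
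$$\sup_n|g^n-g(nh)|_{L-7/2,\nu-p}\lesssim\varepsilon h^p .$$
Since $L-\frac72=S-p-\frac92$, Theorem 2 is proved. ∎
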